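# Group splittings, quasi-isometries and almost invariant sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Papasoglu proved that a group quasi-isometric to a graph of coarse $PD(n)$ groups splits, provided every edge group embeds uniformly in a coarse $PD(n-1)$ space. We show that it is enough for one edge group to have infinite index and finitely many coends in an adjacent vertex group. The other edge groups are arbitrary. Without such an edge the statement is false. We also prove a tree rigidity theorem, in the sense of Mosher, Sageev and Whyte, with no finite depth or finite type hypothesis. Both results rest on a splitting theorem for almost invariant sets, which proves the Kropholler–Roller conjecture.

## §0. Introduction

By Stallings' theorem [St], the large-scale geometry of a finitely generated group decides whether it splits over a finite subgroup. Bowditch [Bo] and Papasoglu [P2] obtained similar results for two-ended subgroups. For larger edge groups most of what is known concerns the coarse $PD(n)$ groups of Kapovich and Kleiner [K-K], a class containing the fundamental groups of closed aspherical PL $n$-manifolds.

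Let $G$ be the fundamental group of a finite graph of such groups, and let $H$ be quasi-isometric to $G$. The case where all edge groups have finite index is treated in [MSW1] and [P1, Theorem 3.1]. For smaller edge groups there are three main results.

- Papasoglu [P1, Theorem 3.4] shows that $H$ splits if every edge group embeds uniformly in a coarse $PD(n-1)$ space. He asks whether any restriction on the edge groups is needed [P1, Question 1].
- Mosher, Sageev and Whyte [MSW2] recover a whole graph of groups for $H$, and allow vertex groups of different dimensions. They assume a crossing graph condition, finiteness properties of all edge groups, and *finite depth*, a bound on chains of strict coarse inclusions of edge spaces.
- Margolis [Ma] detects splittings along a coarse $PD(n-1)$ subspace with three essential complementary components, in any group of type $FP_n$ over $\mathbb Z_2$.

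Let $C$ be a subgroup of infinite index in a finitely generated group $P$. A component of $P-N_r(C)$ is *deep* if it lies in no neighborhood of $C$. The number of *coends* of $C$ in $P$ is the supremum over $r$ of the number of deep components (compare [K-R]). We call an edge of a graph of groups *tame* if its group has infinite index and finitely many coends in at least one adjacent vertex group. We call it *thin* if this holds with exactly one coend.

**Theorem 3.5.** *Let $G$ be the fundamental group of a finite graph of groups whose vertex groups are coarse $PD(n)$ groups, and suppose that at least one edge is tame. Let $f:G\to H$ be a quasi-isometry to a finitely generated group. Then $H$ splits over a subgroup at finite Hausdorff distance from $f(G_e)$, for some tame edge $e$. One may take for $e$ any thin edge or, if there is none, any tame edge.*

The hypothesis of [P1, Theorem 3.4] makes every edge tame (Lemma 1.2), so that theorem is a special case. Here no edge group has to be finitely generated, and $G$ need not be finitely presented. If $G_e$ is finitely generated, the subgroup we obtain is quasi-isometric to it.

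The tame edge cannot be dispensed with. Proposition 4.1 gives a graph of closed surface groups with free edge groups which has finite index in a group that does not split. So Papasoglu's question has a negative answer even when all edge groups have infinite index.

When every edge is thin we recover the whole decomposition.

**Corollary 3.6.** *In Theorem 3.5 suppose that every edge is thin. Then $H$ acts minimally and cocompactly on a tree so that the image under $f$ of each vertex (edge) stabilizer of $G$ is at finite Hausdorff distance from a vertex (edge) stabilizer of $H$. Every other vertex or edge stabilizer of $H$ lies in a neighborhood of the image of an edge stabilizer of $G$.*

This covers HNN extensions of coarse $PD(n)$ groups, $n\ge3$, over finitely generated free groups. Such extensions can have infinite depth, and [MSW2, §1.3] singles them out as beyond the methods of that paper. The corollary comes from Theorems 3.1 and 3.2, which make no use of Poincaré duality.

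The passage from geometry to algebra is made by Theorem 2.1, which has the following consequence.

**Corollary 2.5 (special case).** *Let $J$ be a subgroup of a finitely generated group $G$. If $G$ has a proper $J$-almost invariant subset $A$ with $JAJ=A$, then $G$ splits over a subgroup commensurable with a subgroup of $J$.*

This was conjectured by Kropholler and Roller [K-R]. Special cases are proved in [D-R], [Ni], [K-N] and [Pe]. The closest result is that of Hagen and Touikan [H-T], who assume that $G$ acts cocompactly on the dual cube complex. Dunwoody [Du] proposed a proof of the conjecture and of a statement close to Theorem 2.1, but [H-T] reports that his proof is believed to contain a gap. We do not use it.

The difficulty is that the cuts involved have infinitely many boundary edges. Our new device is to grade the edges so that each cut has only finitely many of lowest grade. The structure trees of Dicks and Dunwoody [D-D] can then be applied one grade at a time.

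Section 1 collects preliminaries and section 2 proves the splitting theorem. Section 3 treats quasi-isometries. There we borrow the division into vertex rigidity and tree rigidity from [MSW2], and the construction of a subgroup from local pictures of a separating set from [P1, Lemma 3.5]. Section 4 contains the counterexample and the cases left open.

## §1. Preliminaries

We write $A^*$ for the complement and $A+B$ for the symmetric difference. A set *separates* two points if it contains exactly one of them. Actions on trees are without inversions, and a subgroup is *elliptic* if it fixes a vertex. A group acting minimally on a tree splits over each edge stabilizer; see [Se] for Bass–Serre theory.

We write $Z\prec Z'$ if $Z\subset N_r(Z')$ for some $r$, and $Z\approx Z'$ if also $Z'\prec Z$. For subgroups of a finitely generated group, $E\prec J$ means that $E\cap J$ has finite index in $E$. Given a nondecreasing function $\rho$, a map $\psi$ is a *$\rho$-embedding* if
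$$d(\psi x,\psi y)\le\rho(d(x,y))\quad\text{and}\quad d(x,y)\le\rho(d(\psi x,\psi y)).$$
A *uniform embedding* is a $\rho$-embedding for some $\rho$. We denote by $\bar f$ a quasi-inverse of a quasi-isometry $f$.

Let $B$ be a set of vertices of a connected graph, and let $\partial B$ be the set of endpoints of edges joining $B$ to $B^*$. We call $B$

- *$R$-shallow* if it contains no ball of radius $R$, and *shallow* if this holds for some $R$;
- *$R$-trivial* if $B$ or $B^*$ is $R$-shallow;
- *essential* if it is $R$-trivial for no $R$.

An $R$-shallow set lies in $N_R(\partial B)$ and has $R$-dense complement. Conversely, if $B\subset N_R(\partial B)$ then $B$ is $(R+1)$-shallow.

Let $C$ be a subgroup of a finitely generated group $P$. Each component of $P-N_r(C)$ has a point at distance $r+1$ from $C$, so there are finitely many $C$-orbits of components. Hence the components that are not deep all lie in one neighborhood of $C$. If $C$ has infinite index, every neighborhood of $C$ is shallow, as one sees by translating a distant point by $C$.

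A *coarse $PD(n)$ space* [K-K, §6] is a uniformly acyclic simplicial complex $Y$ of bounded geometry for which $C_*(Y)$ and $C_c^{n-*}(Y)$ are chain homotopy equivalent, by maps and homotopies of bounded displacement. A *coarse $PD(n)$ group* acts simplicially, properly and cocompactly on such a space. For groups we always take $n\ge1$, so they are infinite. We need two forms of the coarse Alexander duality of [K-K].

**Lemma 1.1.** *Let $P,Q$ be coarse $PD(n)$ groups. For every $\rho$ there is $r$ with the following property. Let $B\subset P$, and let $Z'\ne\emptyset$ be the image of a $\rho$-embedding $\partial B\to Q$. Then there is $B'\subset Q$ with $\partial B'\subset N_r(Z')$ such that $B$ or its complement lies in a neighborhood of $\partial B$ if and only if $B'$ or its complement lies in a neighborhood of $Z'$. The size of either neighborhood is bounded in terms of $\rho$ and the size of the other.*

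**Lemma 1.2.** *Suppose that a subgroup $C$ of a coarse $PD(n)$ group embeds uniformly in a coarse $PD(n-1)$ space. Then $C$ has infinite index and at most two coends. If the image is not coarsely dense, it has one coend.*

*Proof of both lemmas.* Taking preimages under quasi-isometries, we pass between subsets of a group and sets of vertices of its complex. Going there and back changes a set only within bounded distance of its boundary. So we may work in the complexes. We use coefficients mod 2. The duality maps and homotopies have bounded displacement, so they extend to infinite chains and cochains.

For a nonempty set $Z$ of vertices of a coarse $PD(n)$ space $Y$, let $h_*(Z)$ be the homology of the complex of possibly infinite chains supported in some neighborhood of $Z$. By duality $h_i(Z)$ is the cohomology, in degree $n-i$, of the cochains supported in some neighborhood of $Z$. Since $Y$ is acyclic, we obtain:

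- $h_{n+1}(Z)=0$;
- $h_n(Z)$ is $\mathbb Z_2$ if $Z$ is coarsely dense, and $0$ otherwise;
- $h_{n-1}(Z)$ is the space of sets $B$ with $\partial B\prec Z$, modulo those with $B\prec Z$ or $B^*\prec Z$.

Let $\psi$ be a $\rho$-embedding of $Z$ onto a set $Z'$ of vertices of a coarse $PD$ space $Y'$. On vertices, let $\alpha$ be a nearest point map to $Z$ followed by $\psi$. Let $\beta$ be a nearest point map to $Z'$ followed by a section of $\psi$. By induction on skeleta, uniform acyclicity extends $\alpha,\beta$ to chain maps and gives chain homotopies from $\beta\alpha$ and $\alpha\beta$ to the identities. The chain assigned to a simplex stays near the images of its vertices, with a bound depending only on $\rho$ and on the distance of the simplex from $Z$ or $Z'$. These maps therefore act on infinite chains near $Z$ and $Z'$, and induce an isomorphism $h_*(Z)\cong h_*(Z')$. The same bounds control the supports of cycles and of the chains that they bound.

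For Lemma 1.1, take for $B'$ a set representing the image of the class of $B$. For Lemma 1.2, computing in the $PD(n-1)$ space gives $h_n(C)=0$ and $\dim h_{n-1}(C)\le1$, with equality only if the image is coarsely dense. Computing in the $PD(n)$ space, we see that $C$ has infinite index and that $m$ deep components force $\dim h_{n-1}(C)\ge m-1$. ∎

Let a finitely generated group $G$ act cocompactly on a tree $T$. Choose representatives $\sigma_i$ for the orbits of vertices and edges, and put $X_{g\sigma_i}=gG_{\sigma_i}\subset G$. Then $G_\sigma$ acts transitively on $X_\sigma$, and $X_\sigma\approx G_\sigma$. Fix a representative vertex $v_0$ and put $\pi(g)=gv_0$, so that $g\in X_{\pi(g)}$. We have:

**(T1)** The number of $\sigma$ for which $X_\sigma$ meets a given ball is bounded in terms of the radius.

**(T2)** If $v$ is an endpoint of $e$, then $X_e$ lies in a uniform neighborhood of $X_v$. For each $r$ there is $r'$ such that $N_r(X_u)\cap N_r(X_v)\subset N_{r'}(X_e)$ whenever the edge $e$ separates $u$ from $v$.

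To see the last assertion, translate a point of the intersection to $1$. This leaves finitely many possibilities for $u,v$, and hence for $e$.

If the vertex groups are finitely generated, we choose generators so that each $X_v$ is a copy of a Cayley graph of a vertex group inside that of $G$. Balls and boundaries of subsets of $X_v$ refer to this smaller graph. The inclusions $X_v\to G$ are $\rho$-embeddings for a single $\rho$.

A *wall* in a set is a partition into two nonempty parts. Two walls *cross* if all four intersections of their parts are nonempty.

**Proposition 1.3 (Sageev, Dicks–Dunwoody).** *Let $L$ act on a set $\Sigma$, preserving a family $\mathcal W$ of walls with finitely many orbits. Suppose that any two points are separated by finitely many walls, and that each wall crosses finitely many others. Then there are an $L$-tree $T$, an equivariant map $\phi:\Sigma\to VT$ and a number $b$ with two properties. Each edge stabilizer has a finite orbit in $\mathcal W$. For each wall there is a set of at most $b$ edges, one of which separates $\phi(x)$ from $\phi(y)$ whenever the wall separates $x$ from $y$.*

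*Proof.* The set $\Sigma$ maps equivariantly to the 1-skeleton $Y$ of the dual cube complex [Sa], [C-N]. This is a connected graph to which the walls extend. An edge dual to a wall is determined by its position relative to the walls crossing that wall. So each wall has at most $k$ dual edges, for some fixed $k$.

By [D-D, Theorem II.2.20], the Boolean ring generated by the sets of vertices of $Y$ with at most $k$ boundary edges is generated by an invariant nested family of such sets. Moreover, this family consists of the preimages of the half-trees under an equivariant map from $VY$ to an $L$-tree. We subdivide to remove inversions. An edge stabilizer preserves a finite nonempty set of edges of $Y$, and hence of walls. Each wall is a finite Boolean combination of preimages of half-trees, and there are finitely many orbits of walls. ∎

## §2. Almost invariant sets and trees

Let $G$ act on a set $W$. Let $\Omega$ be the collection of all subsets of $W$ having finite symmetric difference with a given one, and suppose that $G$ preserves $\Omega$. We give $\Omega$ the metric $|x+y|$. A subgroup of $G$ is *bounded* if its orbits in $\Omega$ are bounded.

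**Theorem 2.1.** *Suppose that $G$ is finitely generated and that the stabilizer $G_w$ of every $w\in W$ is bounded. Then $G$ acts cocompactly on a tree whose elliptic subgroups are exactly the bounded subgroups, and whose edge stabilizers each have a finite orbit in $W$.*

*Proof.* Fix $x_0\in\Omega$. Let $W_0$ be the union of the finitely many orbits that meet $x_0+gx_0$ for some generator $g$. Then $x_0+gx_0\subset W_0$ for all $g\in G$. Intersecting all sets with $W_0$ does not change the bounded subgroups. So we may assume that $W$ has finitely many orbits. In particular $W$ and $\Omega$ are countable. Limits of sets will always be pointwise limits of their indicator functions.

**Lemma 2.2.** *Let $W$ be countable and let $P$ be bounded. Then the closure of any $P$-orbit in $\Omega$ contains a finite $P$-orbit.*

*Proof.* Balls of $\Omega$ are closed in $2^W$. So the closure is a countable compact Hausdorff space contained in $\Omega$. Its last nonempty Cantor–Bendixson derivative is finite and $P$-invariant. ∎

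We can therefore choose finite nonempty sets $Z_w\subset\Omega$ with $Z_{gw}=gZ_w$. Let $c$ bound their sizes.

Make $\Omega$ a connected graph by joining $x$ to $x+\{w\}$. We say that this edge has *direction* $w$ and *order*
$$\min_{z\in Z_w}|(x+z)-\{w\}|.$$
The action of $G$ preserves orders. For $A\subset\Omega$, let $\delta A$ be the set of edges joining $A$ to $A^*$, and let $\delta_jA$ consist of those of order $j$. Let $\|A\|$ be the number of directions occurring in $\delta A$. If $S$ is the set of these directions, whether $x$ lies in $A$ depends only on $x\cap S$. We have
$$\delta(A+B)=\delta A+\delta B,\qquad \delta(A\cap B)\subset\delta A\cup\delta B.$$
Define the $G$-invariant families
$$\mathcal B_j(s)=\{A\subset\Omega:\ \|A\|\le s\text{ and every edge of }\delta A\text{ has order}\ge j\}.$$
They have two basic properties.

**(i)** *If $A\in\mathcal B_j(s)$, then $|\delta_jA|\le\nu(s):=cs2^s$.*

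Indeed, let $\{x,x+\{w\}\}\in\delta_jA$, and let $z\in Z_w$ realize its order. Suppose that $x+z$ contained some $w'\notin S$. Adding $\{w'\}$ to both endpoints would give an edge of $\delta A$ of order less than $j$. So $x+z\subset S$, and the bound follows.

**(ii)** *Every sequence in $\mathcal B_j(s)$ has a subsequence $A_i$ converging to some $A\in\mathcal B_j(s)$, and $\delta_jA\subset\delta_jA_i$ for large $i$.*

A convergent subsequence exists since $\Omega$ is countable. Each finite subset of $\delta A$ lies in $\delta A_i$ for large $i$. This gives $A\in\mathcal B_j(s)$, and then (i) gives the inclusion.

Call a subgroup $L\le G$ *$(j,s)$-confined* if it has an orbit in $\Omega$ no two points of which are separated by a member of $\mathcal B_j(s)$. Call $L$ *relatively finitely generated* if it is generated by finitely many elements and finitely many bounded subgroups. An $L$-tree is *admissible* if all bounded subgroups of $L$ are elliptic, and each edge stabilizer is bounded and has a finite orbit in $W$. Admissibility passes to subgroups.

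**Lemma 2.3.** *For all $j\ge0$ and $s\ge1$ there is $s'$ with the following property. If $L$ is relatively finitely generated and $(j+1,s')$-confined, there are finitely many admissible $L$-trees such that any subgroup of $L$ elliptic in all of them is bounded or $(j,s)$-confined.*

*Proof.* Put $r_0=1$ and $r_{k+1}=r_k+s\nu(r_k)$. Set
$$t=\max(s,r_j),\qquad \ell=\nu(t),\qquad t_m=4^{\ell-m}t\quad(0\le m\le\ell),\qquad s'=t_0.$$
Let $O=Lx$ be an orbit showing that $L$ is $(j+1,t_0)$-confined. Let $\Sigma\supset O$ be the set of points of $\Omega$ that no member of $\mathcal B_{j+1}(t_0)$ separates from $x$. It is $L$-invariant and closed in $\Omega$. We call a set *constant on $\Sigma$* if it contains $\Sigma$ or misses it. Thus any $A\in\mathcal B_j(t_0)$ with $\delta_jA=\emptyset$ is constant on $\Sigma$.

*Step 1: tight sets.* For $1\le m\le\ell$, call $A\in\mathcal B_j(t_m)$ *$m$-tight* if $|\delta_jA|=m$ and no $A'\in\mathcal B_j(3t_m)$ satisfies $\emptyset\ne\delta_jA'\subsetneq\delta_jA$.

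Suppose that $A\in\mathcal B_j(t_m)$ has $|\delta_jA|=m$ but is not tight. Write $A=A'+(A+A')$ with $A'$ as above. Both summands lie in $\mathcal B_j(t_{m-1})$, and their sets $\delta_j$ divide $\delta_jA$ into two nonempty parts. By induction on $m$, the set $A$ is a sum of at most $m$ tight sets. So every member of $\mathcal B_j(t)$ is constant on $\Sigma$ or is a sum of at most $\ell$ tight sets.

*Step 2: walls.* Fix $m$, and consider the walls of $\Sigma$ induced by $m$-tight sets. Two such sets with the same $\delta_j$ induce the same partition, since their sum is constant on $\Sigma$. We also have:

$(*)$ *If $m$-tight sets $A_i$ with pairwise distinct $\delta_jA_i$ converge to $A$, then $\delta_jA=\emptyset$. In particular $A$ is constant on $\Sigma$.*

Indeed, by (ii) the set $\delta_jA$ is a proper subset of $\delta_jA_i$ for large $i$, and $A_i$ is tight.

By (ii) and $(*)$, the $m$-tight sets separating two given points of $\Sigma$ have only finitely many distinct $\delta_j$. So two points are separated by finitely many walls. It also follows that the stabilizer in $L$ of a wall preserves a finite nonempty set of edges of $\Omega$. This stabilizer is therefore bounded and has a finite orbit in $W$.

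Next we show that each wall crosses finitely many others. Otherwise there are $m$-tight sets $B,A_1,A_2,\dots$ such that the $A_i$ induce distinct walls, all crossing that of $B$. We may assume that $A_i\to A$. Put $A_i'=A_i+A$. By $(*)$, the set $A_i'$ induces the same wall as $A_i$, and $\delta_jA_i'=\delta_jA_i$.

Since $A_i'\to\emptyset$, for large $i$ no edge of $\delta_jB$ has an endpoint in $A_i'$. Hence $\delta_j(A_i'\cap B)$ and $\delta_j(A_i'\cap B^*)$ are contained in $\delta_jA_i$, and they partition it. Both intersections lie in $\mathcal B_j(3t_m)$. By tightness one of them has empty $\delta_j$, and so is constant on $\Sigma$. It does not contain $\Sigma$, so it misses $\Sigma$. This contradicts the crossing.

*Step 3: trees.* Let $\mathcal W_m$ consist of those walls from Step 2 that separate two points of $O$. Each bounded subgroup of $L$ has a finite orbit in $\Sigma$, by Lemma 2.2. As $L$ is relatively finitely generated, there is a finite set $F\subset\Sigma$ containing $x$ such that $L$ is generated by elements $g$ with $gF\cap F\ne\emptyset$. Any two points of $O$ are joined by a chain of overlapping translates of $F$. So each wall of $\mathcal W_m$ has a translate separating two points of $F$, and $\mathcal W_m$ has finitely many orbits.

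Proposition 1.3 now gives trees $T_1,\dots,T_\ell$ and equivariant maps $\phi_m:\Sigma\to VT_m$. The trees are admissible, by Step 2 and because bounded subgroups have finite orbits in $\Sigma$. By Step 1 there is a number $M$ with the following property. For each $A\in\mathcal B_j(t)$ there is a set $F_A$ of at most $M$ edges of $T_1\sqcup\dots\sqcup T_\ell$ such that, if $A$ separates two points of $O$, some edge of $F_A$ separates their images.

*Step 4: elliptic subgroups.* Let $P\le L$ be unbounded and fix a vertex $p_m$ of each $T_m$. We must show that $P$ is $(j,s)$-confined.

For $y\in O$, let $\Delta(y)$ be the finite set of edges on the segments $[p_m,\phi_m(y)]$, $1\le m\le\ell$. Then $\Delta(gy)=g\Delta(y)$ for $g\in P$. Edge stabilizers are bounded, so $P$ has no finite orbit of edges. A group acting without finite orbits can move any finite set off any other [Ne]. So there are $x_1,x_2,\ldots\in Px$ with the sets $\Delta(x_i)$ pairwise disjoint. We may assume that the $x_i$ converge to a subset $\xi$ of $W$, possibly outside $\Omega$. Call $A\subset\Omega$ *large* if $x_i\in A$ for all but finitely many $i$.

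If $A\in\mathcal B_j(t)$, all points $y\in O$ with $\Delta(y)\cap F_A=\emptyset$ lie on the same side of $A$. For any $g\in P$ these points include $g^{-1}x_i$ for all but at most $M$ indices $i$. Consequently:

$(**)$ *If $A\in\mathcal B_j(t)$, then $A$ or $A^*$ is large. If $A$ is large, then $x_i\in A$ for all but at most $M$ indices $i$, and $gA$ is large for all $g\in P$.*

It is enough to find $z\in\Omega$ lying in every large member of $\mathcal B_j(s)$. For then, by $(**)$, no member of $\mathcal B_j(s)$ separates two points of $Pz$. Suppose there is no such point. For each $z\in\Omega$ choose a large $U_z\in\mathcal B_j(s)$ with $z\notin U_z$.

Fix $w\in W$. The set $E_0$ of points of $\Omega$ that agree with $\xi$ at $w$ is large and lies in $\mathcal B_0(1)$. We construct large sets $E_0\supset E_1\supset\dots\supset E_j$ with $E_k\in\mathcal B_k(r_k)$. Given $E_k$ with $k<j$, choose an endpoint $z$ of each of the at most $\nu(r_k)$ edges of $\delta_kE_k$. Let $E_{k+1}$ be the intersection of $E_k$ with these sets $U_z$.

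No edge of $\delta U_z$ has order $\le k$. So any edge of $\delta E_{k+1}$ of order $\le k$ would belong to $\delta_kE_k$. For the same reason, both endpoints of each edge of $\delta_kE_k$ lie outside the corresponding $U_z$, and hence outside $E_{k+1}$. Thus $E_{k+1}\in\mathcal B_{k+1}(r_{k+1})$, as required.

Applying $(**)$ to $E_j$, we see that $x_i$ disagrees with $\xi$ at $w$ for at most $M$ indices $i$. This holds for every $w$. So $\xi$ agrees with $x_1$ wherever $x_1,\dots,x_{M+1}$ all agree, and therefore $\xi\in\Omega$. Membership in $U_\xi$ depends on finitely many coordinates, $U_\xi$ is large, and $x_i\to\xi$. Hence $\xi\in U_\xi$, a contradiction. ∎

Call $L$ *resolvable* if it has a cocompact admissible tree with bounded vertex stabilizers. Bounded groups are resolvable, the tree being a point. The theorem asserts that $G$ is resolvable. The next lemma is the usual refinement of a graph of groups.

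**Lemma 2.4.** *Let $L$ be relatively finitely generated and let $T_1,\dots,T_\ell$ be admissible $L$-trees. If every relatively finitely generated subgroup of $L$ elliptic in all the $T_m$ is resolvable, then so is $L$.*

*Proof.* By induction on $\ell$, every relatively finitely generated subgroup elliptic in $T_1$ is resolvable. Choose a finite subtree of $T_1$ containing a vertex, its images under the finitely many generating elements, and a fixed point of each generating bounded subgroup. Its translates form a cocompact subtree $T$.

The vertex groups of $T$ are relatively finitely generated. To see this, conjugate the generating bounded subgroups into vertex groups of the quotient graph of groups, adding the conjugators to the generating elements. Write these finitely many elements as words in stable letters and elements of vertex groups. Let $L_v'\le L_v$ be generated by the incident edge groups, together with those bounded subgroups and letters that lie in $L_v$. The groups $L_v'$ and the stable letters generate $L$. By normal forms, the group they generate meets $L_v$ in $L_v'$. So $L_v=L_v'$.

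Each $L_v$ is therefore resolvable, by a tree $T_v$. Replace each vertex $v$ of $T$ equivariantly by $T_v$. Attach each incident edge at a vertex fixed by its stabilizer, which is possible because that stabilizer is bounded. A bounded subgroup of $L$ fixes some $v$, and then a vertex of $T_v$. So the new tree shows that $L$ is resolvable. ∎

We can now finish the proof of the theorem. Put $s_0=1$, and let $s_{j+1}$ be the number given by Lemma 2.3 for $(j,s_j)$. A $(0,1)$-confined group fixes a point of $\Omega$, so it is resolvable. By Lemmas 2.3 and 2.4 and induction on $j$, every relatively finitely generated $(j,s_j)$-confined subgroup is resolvable.

Join $x_0$ to $gx_0$ by a path for each generator $g$ of $G$, and let $D$ bound the orders of the edges on these paths. Any two points of $Gx_0$ are joined by a path whose edges have order at most $D$. So $G$ is $(D+1,s)$-confined for every $s$, and hence resolvable. ∎

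A set $A\subset G$ with $JA=A$ is *$J$-almost invariant* if $\partial A\prec J$. It is *proper* if neither $A\prec J$ nor $A^*\prec J$.

**Corollary 2.5.** *Let $A$ be a proper $J$-almost invariant subset of a finitely generated group $G$. Suppose that the number of cosets $gJ$ for which $gA$ separates $x$ from $y$ is bounded independently of $x,y\in J$. Then $G$ splits over a subgroup $E\prec J$. This applies in particular if $AJ=A$.*

*Proof.* Let $W=G/J$ and $\iota(x)=\{gJ:x\in gA\}$. If $gA$ separates $x$ from $y$, then $gJ$ passes within a fixed distance of a geodesic from $x$ to $y$. So $\iota(x)+\iota(y)$ is finite, and $\iota$ maps $G$ equivariantly into a single class $\Omega$. By hypothesis $J$ is bounded, and so are its conjugates.

If $G$ were bounded, the union of the members of a finite orbit would be an invariant element of $\Omega$, and hence equal to $\emptyset$ or $W$. Then $\iota(1)=\{gJ:g^{-1}\in A\}$ would be finite or cofinite, contrary to properness. So the tree of Theorem 2.1 has no fixed point. An edge stabilizer of its minimal subtree has a finite orbit in $G/J$, and we take for $E$ a suitable conjugate.

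Finally, if $AJ=A$, no translate $gA$ separates two points of $J$. ∎

## §3. Graphs of groups

We begin with tree rigidity. In the following theorem neither the vertex groups nor the edge groups need be finitely generated.

**Theorem 3.1.** *Let a finitely generated group $G$ act cocompactly on a tree $T$ with at least one edge. Suppose that each edge stabilizer has infinite index in the stabilizers of both endpoints. Let $f:G\to H$ be a quasi-isometry. Suppose there is $K$ such that, for each $h\in H$ and each vertex $v$, the set $hf(X_v)$ lies in $N_K(f(X_{v'}))$ for some vertex $v'$. Then $H$ acts minimally and cocompactly on a tree $T'$ such that:*

*(a) for each vertex $v$ of $T$ there is a vertex $y$ of $T'$ with $H_y\approx f(G_v)$;*

*(b) for each edge $e$ of $T$ there is an edge $\varepsilon$ of $T'$ with $H_\varepsilon\approx f(G_e)$;*

*(c) every edge stabilizer of $T'$, and every vertex stabilizer not occurring in (a), lies in a neighborhood of some $f(G_e)$.*

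*Proof.* Put $V=VT$ and $Y_\sigma=f(X_\sigma)$. By (T2) and the hypothesis on indices, $Y_u\prec Y_v$ implies $u=v$. Applying the hypothesis on $f$ to $h$ and $h^{-1}$, we see that $v'$ is unique and that $hY_v$ is at Hausdorff distance at most $K$ from $Y_{v'}$. So $hv=v'$ defines an action of $H$ on the set $V$. It need not preserve adjacency.

Let $Z_v$ be the $r$-neighborhood of $\bigcup_{h\in H}hY_{h^{-1}v}$, where $r$ is so large that $Y_e\subset Z_v$ for all edges $e$ at $v$. Then $hZ_v=Z_{hv}$, and $Z_v$ is uniformly close to $Y_v$. As $x$ ranges over $Z_u\cap Z_v$, the pair $(x^{-1}u,x^{-1}v)$ takes finitely many values, by (T1). Points giving the same value lie in the same orbit of $H_u\cap H_v$. Therefore
$$H_v\approx Y_v,\qquad H_u\cap H_v\approx Y_e\quad\text{for each edge }e=[u,v].$$

By (T2) there is $r'$ such that $Z_u\cap Z_{u'}\subset N_{r'}(Z_v)$ whenever $v\in[u,u']$. On $V-\{v\}$ consider the equivalence relation generated by the pairs $u,u'$ with $Z_u\cap Z_{u'}\not\subset N_{r'}(Z_v)$. Call its classes *$v$-classes*. Each of them lies in one component of $T-v$.

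Let $W$ be the countable $H$-set of pairs $(v,U)$ with $U$ a $v$-class, and put
$$\iota(u)=\{(v,U)\in W:u\in U\}.$$
The map $\iota$ is equivariant. Suppose that $u,u'$ are adjacent, and pick $x\in Z_u\cap Z_{u'}$. If $(v,U)\in\iota(u)+\iota(u')$, then $x\in N_{r'}(Z_v)$. Each $v$ contributes at most two pairs, so $\iota(u)+\iota(u')$ is finite by (T1). Thus $\iota(V)$ lies in a single class $\Omega$. For arbitrary $u\ne u'$ each vertex of $[u,u']$ contributes a pair, so
$$|\iota(u)+\iota(u')|\ge d_T(u,u').$$
The stabilizer of $(v,U)$ fixes $\iota(v)$. Hence Theorem 2.1 applies.

We claim that a subgroup $P\le H$ is bounded exactly when it has a finite orbit in $V$. One direction is clear. Suppose that $P$ is bounded, so that an orbit $Pu$ is bounded in $T$. For $\xi\in\Omega$, let $E(\xi)$ be the set of $v$ for which $\xi$ contains no pair $(v,U)$. This set is finite, because $E(\iota(u))=\{u\}$.

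Let $\xi$ be a limit of points $\iota(u_i)$ with $u_i\in Pu$. As the $u_i$ are bounded in $T$, after passing to a subsequence they all equal some vertex $v$, or lie in distinct components of $T-v$ for some $v$. In both cases $v\in E(\xi)$. By Lemma 2.2 some such $\xi$ has a finite $P$-orbit. The union of the sets $E(g\xi)$, $g\in P$, is then finite, nonempty and invariant. This proves the claim.

So there are cocompact $H$-trees whose elliptic subgroups are the subgroups with a finite orbit in $V$. Let $T'$ be one with the fewest orbits of edges. It is minimal. For $P\le H$, let $F(P)$ be the union of the finite $P$-orbits in $V$. If $u\in F(P)$ then $P\prec Y_u$. Hence $F(H_u)=\{u\}$. Also, by (T2), $P\prec Y_e$ for every edge $e$ separating two points of $F(P)$.

Choose equivariantly a vertex $\phi(u)$ of $T'$ fixed by $H_u$. The set $F(H_{\phi(u)})$ is nonempty and contained in $\{u\}$. So $H_{\phi(u)}$ fixes $u$ and equals $H_u$. This proves (a).

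Let $e=[u,v]$, and let $y_0,\dots,y_m$ be the segment from $\phi(u)$ to $\phi(v)$. It is fixed by $H_u\cap H_v$. Choose $u_i\in F(H_{y_i})$ with $u_0=u$ and $u_m=v$. For some $i$ the edge $e$ separates $u_i$ from $u_{i+1}$. The stabilizer of $[y_i,y_{i+1}]$ then lies in a neighborhood of $Y_e$ and contains $H_u\cap H_v$. This proves (b).

For (c) it suffices to show that $F(H_y)=\{u\}$ implies $y=\phi(u)$, for then $F(P)$ has at least two points for each group $P$ in (c). Suppose that $F(H_y)=\{u\}$ and $y\ne\phi(u)$. Then $H_y\le H_u$, so $H_y$ fixes the first edge $[y,y']$ of $[y,\phi(u)]$. If $y'$ is not in the orbit of $y$, collapsing the orbit of this edge does not change the elliptic subgroups, contrary to the choice of $T'$. If $y'=hy$, then $\{hu\}=F(H_{y'})\subset F(H_y)=\{u\}$. So $h$ fixes $\phi(u)$, which is impossible since $y'$ is closer to $\phi(u)$ than $y$ is. ∎

**Definition.** Let $C$ be a subgroup of a finitely generated group, with the induced metric. An infinite finitely generated group $P$ is *inseparable by $C$* if for every $\rho$ there is $R$ such that each $B\subset P$ whose boundary admits a $\rho$-embedding in $C$ is $R$-trivial.

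**Theorem 3.2.** *Let $G$ be the fundamental group of a finite graph of groups with at least one edge, in which every vertex group is inseparable by every edge group. Then the conclusions of Theorem 3.1 hold for its Bass–Serre tree $T$ and every quasi-isometry $f:G\to H$.*

*Proof.* A ball of radius $R$ in an infinite group is not $R$-trivial. So, for each $\rho$, sufficiently large balls of the spaces $X_v$ do not $\rho$-embed in any $X_e$. In particular the edge groups have infinite index.

Fix $h\in H$ and a vertex $v$, and put $q=\bar f\circ h\circ f$. The constants below do not depend on $h$, $v$ or $e$. By the first paragraph each set
$$S_e(k)=\{x\in X_v:q(x)\in N_k(X_e)\}$$
is shallow in $X_v$. Since this is true for all $k$, the complement of $S_e(k)$ contains arbitrarily large balls. So two sets of this form never cover $X_v$.

For an edge $e$, divide $X_v$ in two according to the side of $e$ on which $\pi q(x)$ lies. By (T2) the boundary lies in $S_e(k_0)$ for a fixed $k_0$, so it $\rho$-embeds in $X_e$ for a fixed $\rho$. One part is therefore $R$-shallow, and lies in $S_e(k)$ for a fixed $k$. Orient $e$ away from the corresponding half-tree.

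No vertex has two outgoing edges $e,e'$, since then $S_e(k)$ and $S_{e'}(k)$ would cover $X_v$. Hence there is at most one vertex with no outgoing edge. Given $x\in X_v$, follow the arrows from $\pi q(x)$. Each edge $e$ traversed has $q(x)\in N_k(X_e)$. By (T1) the path stops, at a vertex $v'$ independent of $x$. If the path is trivial, then $q(x)\in X_{v'}$. Otherwise its last edge shows that $q(x)$ is uniformly close to $X_{v'}$. So Theorem 3.1 applies. ∎

We turn to coarse $PD(n)$ vertex groups. In the next two lemmas $Q$ is a coarse $PD(n)$ group, and $C\le Q$ has infinite index and finitely many coends.

**Lemma 3.3.** *Let $P$ be a coarse $PD(n)$ group. For every $\rho$ there is $R$ with the following property. If $B\subset P$ is not $R$-trivial and $\psi:\partial B\to C$ is a $\rho$-embedding, then $C$ has at least two coends, $\psi(\partial B)$ is $R$-dense in $C$, and $B$ is essential.*

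*Proof.* Take $r$ and $B'\subset Q$ from Lemma 1.1. Each component of $Q-N_r(C)$ lies in $B'$ or in its complement.

Suppose that all the deep components lie on one side. The other side then lies in a fixed neighborhood of $C$, so it is $k$-shallow for a fixed $k$. It therefore lies in $N_{k+r}(\psi(\partial B))$. By Lemma 1.1, $B$ is $R$-trivial once $R$ is large enough.

So both sides contain deep components. Then $C$ has at least two coends, and $B$ is essential by Lemma 1.1. The finitely many deep components all meet some ball about $1$. As $C$ permutes them, they all meet the ball of the same radius about any point of $C$. Each of these balls meets $\partial B'$, which gives the density. ∎

**Lemma 3.4.** *Apart from the assertion that $B$ is essential, Lemma 3.3 also holds when $P$ is the fundamental group of a finite graph of groups with coarse $PD(n)$ vertex groups and no thin edge.*

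*Proof.* The boundary of $B\cap X_u$ in $X_u$ lies in $\partial B$. So Lemma 3.3 applies to all these sets with one constant $R_1$. If one of them is not $R_1$-trivial, we are done. Otherwise label each vertex $u$ by $B$ or $B^*$, choosing a set that is $R_1$-dense in $X_u$. If all labels agree, then $B$ is $R_1$-trivial, because the $X_u$ cover $P$.

We may therefore assume that the endpoints $u,u'$ of some edge $e$ have different labels. Then $X_e$ lies in a uniform neighborhood of $\partial B$. Since $e$ is not thin, there is an essential set $E\subset X_u$ with $\partial E\prec X_e$. Indeed, if $G_e$ has infinite index in the vertex group, take one of several deep components. If the index is finite, take a union of annuli of growing widths with growing gaps. There are finitely many orbits of edges, so the constants can be chosen uniformly.

A nearest point map $\partial E\to\partial B$ followed by $\psi$ is a $\rho'$-embedding, with $\rho'$ independent of $B$. Its image lies in $\psi(\partial B)$. Now apply Lemma 3.3 to $E$. ∎

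**Theorem 3.5.** *Let $G$ be the fundamental group of a finite graph of groups whose vertex groups are coarse $PD(n)$ groups, and suppose that at least one edge is tame. Let $f:G\to H$ be a quasi-isometry to a finitely generated group. Then $H$ splits over a subgroup at finite Hausdorff distance from $f(G_e)$, for some tame edge $e$. One may take for $e$ any thin edge or, if there is none, any tame edge.*

*Proof.* **Case 1: there is a thin edge.** Collapse all the edges that are not thin. By Lemma 3.4 each new vertex group is inseparable by each remaining edge group. Theorem 3.2 gives the result.

**Case 2: there is no thin edge.** Let $e=[v,w]$ be a tame edge of the Bass–Serre tree. Throughout, $u$ stands for $v$ or $w$. We apply Lemmas 3.3 and 3.4 with $C=G_e$, which we identify coarsely with $X_e$. Uniform bounds are bounds independent of the element $h\in H$ under discussion.

A ball is not essential, so by Lemma 3.3 a vertex group cannot embed uniformly in $C$. Thus $G_e$ has infinite index in both $G_v$ and $G_w$. Since $G_e$ preserves $X_u$ and is transitive on $X_e$, we get:

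**(1)** For each $k$ there is $k'$ such that the $k'$-ball about any point of $X_e$ contains a $k$-ball of $X_u$ disjoint from $N_k(X_e)$. In particular $X_u\cap N_k(X_e)$ is shallow in $X_u$.

For $B\subset H$ put $B_u=X_u\cap f^{-1}(B)$ and $B^*_u=X_u-B_u$. The complement of an $R$-shallow set is $R$-dense, so:

**(2)** If $B^*_v$ and $B_w$ are $R$-shallow, then $f(X_e)$ lies in a neighborhood of $\partial B$ whose size depends only on $R$.

Let $A$ be the set of $x\in H$ for which $\pi\bar f(x)$ is on the same side of $e$ as $v$, and let $S=\partial A$. By (T2) we have $S\prec f(X_e)$ and $A^*_v,A_w\prec X_e$. By (1) the last two sets are $a$-shallow for some $a$. So (2) gives $S\approx f(X_e)$.

There is $R$ such that every translate $B=hA$ satisfies:

**(3)** Either $B_u$ is $R$-trivial, or $B_u$ is essential and the $R$-ball about each point of $hS$ contains the images under $f$ of an $a$-ball in $B_u$ and of an $a$-ball in $B^*_u$.

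Indeed, $f(\partial B_u)$ lies in a uniform neighborhood of $hS$. So $\bar fh^{-1}f$, followed by a nearest point map, embeds $\partial B_u$ in $X_e$ with uniform $\rho$. By Lemma 3.3 the set $B_u$ is uniformly trivial or essential. In the second case the set of centers of $a$-balls contained in $B_u$ is also essential, and its boundary lies within $a+1$ of $\partial B_u$. By Lemma 3.3 again, the image of this boundary under $f$ comes uniformly close to every point of $hS$. The same applies to $B^*_u$, which proves (3).

Consider the subgroup
$$J=\{h\in H:\ hS\approx S\ \text{ and }\ A+hA\prec S\}.$$
We claim that $J\approx S$.

Let $h\in J$ and $B=hA$. Then $B^*_v,B_w\prec X_e$. By (1) these sets are shallow and their complements are not, so by (3) they are $R$-shallow. By (2), $h^{-1}S$ lies in a uniform neighborhood of $S$. Thus $J\prec S$.

For the converse, fix a large number $\lambda$. Say that $x,y\in S$ have the same type if $x^{-1}A$ and $y^{-1}A$ agree on the $\lambda$-ball about $1$. There are finitely many types. So it suffices to show that $h=xy^{-1}$ lies in $J$ whenever $x,y$ have the same type.

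The set $B=hA$ agrees with $A$ on the $\lambda$-ball about $x\in S\cap hS$. Since $A^*_v$ and $A_w$ are $a$-shallow, the second alternative of (3) is impossible when $\lambda\ge R$. By (1), for large $\lambda$ the sets $B_v$ and $B^*_w$ contain $R$-balls. So $B^*_v$ and $B_w$ are $R$-shallow. By (2), and by symmetry in $x$ and $y$, the Hausdorff distance from $S$ to $hS$ has a uniform bound independent of $\lambda$.

Now put $D=f^{-1}(A+B)\subset G$. Its boundary lies in a uniform neighborhood of $X_e$, of size independent of $\lambda$. On the other hand $D$ misses a ball centered on $X_e$ whose radius tends to infinity with $\lambda$. Apply Lemma 3.4 to $G$ and a nearest point map $\partial D\to X_e$. For large $\lambda$ the image fails the density condition, and $D^*$ contains a large ball, so $D$ is shallow. Hence $D\prec X_e$. Since also $\partial(A+B)\prec S$, we get $A+B\prec S$. So $h\in J$, and the claim is proved.

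Choose $r$ with $S\subset N_r(J)$, and let $A'$ be the union of the deep components of $H-N_r(J)$ that lie in $A$. The definition of $J$ gives $JA'=A'$. The components that are not deep lie in one neighborhood of $J$, so $A+A'\prec J$. By (1), $A'$ is a proper $J$-almost invariant set. To apply Corollary 2.5 we check:

**(4)** For each $B=hA$, the set $S$ lies in a uniform neighborhood of $B$ or of $B^*$.

This is clear if $B_v$ or $B_w$ is $R$-trivial. Otherwise (3) puts $hS$ within $R$ of both $f(X_v)$ and $f(X_w)$. By (T2), $hS$ then lies in a uniform neighborhood of $S$. So the boundary of the essential set $B_v$ lies in a uniform neighborhood of $X_e$. Lemma 3.3, applied to a nearest point map, shows that $X_e$ lies in a uniform neighborhood of $\partial B_v$. This proves (4).

Suppose that $hA'$ separates $x,y\in J$. If both points were far from $hJ$, one would be far from $hA$ and the other far from $hA^*$, contrary to (4). So $hJ$ passes uniformly close to $x$ or $y$, and the number of such cosets is bounded. By Corollary 2.5, $H$ splits over a subgroup $E\prec J$.

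Take the preimage of a half-tree of this splitting under an orbit map. It is an essential subset of $H$, since both half-trees are unbounded and the orbit map is Lipschitz and coarsely onto. Its boundary lies in a neighborhood of $E$. Its preimage under $f$ is therefore an essential subset of $G$ with boundary in a neighborhood of $\bar f(E)\prec X_e$. By Lemma 3.4 this boundary comes uniformly close to every point of $X_e$. Hence $E\approx f(G_e)$. ∎

**Corollary 3.6.** *If every edge in Theorem 3.5 is thin, then $H$ acts minimally and cocompactly on a tree satisfying (a), (b) and (c) of Theorem 3.1.*

*In particular, let $n\ge3$, and let $G$ be the fundamental group of a finite graph of groups with coarse $PD(n)$ vertex groups and finitely generated virtually free edge groups. Then any finitely generated group quasi-isometric to $G$ is the fundamental group of a finite graph of groups with virtually free edge groups, in which each vertex group is virtually free or quasi-isometric to a vertex group of $G$.*

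*Proof.* The first statement follows from Lemma 3.3 and Theorem 3.2. A finitely generated virtually free group embeds uniformly in $\mathbb H^{n-1}$ with image that is not coarsely dense. So in the second statement all edges are thin, by Lemma 1.2. The groups in (b) are quasi-isometric to virtually free groups, and so are virtually free. Each group in (c) has a finite index subgroup contained in one of them. ∎

## §4. A counterexample and questions

We show that Theorem 3.5 fails without a tame edge.

**Proposition 4.1.** *There is a group $H$ that fixes a point in every action on a tree, and has a finite index subgroup $G$ splitting as a finite graph of closed hyperbolic surface groups with finitely generated free edge groups.*

*Proof.* Let $\Gamma$ be the right-angled Coxeter group whose generators are the vertices of a 3-cube, adjacent vertices commuting. Let $a,b$ be opposite vertices. The other six span a hexagon, so they generate the reflection group $P$ of a right-angled hyperbolic hexagon. Let $P_a,P_b\cong\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$ be generated by the neighbors of $a$ and of $b$. Then
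$$\Gamma=(\langle a\rangle\times P_a)*_{P_a}P*_{P_b}(P_b\times\langle b\rangle).$$
Map $\Gamma$ to $\mathbb Z_2$ by killing $P$ and sending $a,b$ to the generator. The kernel is a graph of groups with two vertex groups isomorphic to $P$ and two edge groups $P_a,P_b$. Let $G$ be a torsion-free subgroup of finite index in this kernel.

Let $\Phi$ be the symmetry group of the cube, and put $H=\Gamma\rtimes\Phi$. Let $\tau\in\Phi$ be the reflection exchanging $a$ with a neighbor. Then $H$ is generated by $\langle a\rangle$, $\langle\tau\rangle$ and the stabilizer of $a$ in $\Phi$. Any two of these three groups generate a finite group. So in any $H$-tree their fixed subtrees meet pairwise, and hence have a common point. ∎

For $n\ge4$ the same fixed point argument applies to the product of $H$ with the affine Coxeter group of type $\tilde A_{n-2}$. This product contains $G\times\mathbb Z^{n-2}$ with finite index, so there are counterexamples in these dimensions too.

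Our results leave the following questions open. In both, $G$ is the fundamental group of a reduced finite graph of groups with coarse $PD(n)$ vertex groups, and $H$ is quasi-isometric to $G$.

**Question 1.** Suppose that no edge is tame, and that there are edge groups of both finite and infinite index. Must $H$ split over a group coarsely equivalent to an edge group?

**Question 2.** Suppose that the graph has an edge, and that every edge group has infinite index and infinitely many coends. Must some finite index subgroup of $H$ split?
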